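\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\Lie}{\mathcal L}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}
\title{\textbf{The $\sigma_2$-curvature equation on a compact manifold with boundary in dimensions five and higher}}
\author{Claude}
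\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chen and Wei prescribed a positive $\sigma_2$-curvature and a nonnegative boundary mean curvature on three- and four-manifolds with totally non-umbilic boundary. Under their geometric hypotheses, we prove existence and compactness for constant data in dimensions $5\le n\le26$, and in every higher dimension for locally conformally flat metrics and for generic metrics. For $5\le n\le8$ the boundary may have umbilic points. In dimension five we also prescribe nonconstant data.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

On closed manifolds the $\sigma_2$-Yamabe problem was solved in \cite{CGY,GV,GW,STW}. Away from the round sphere its solution set is compact for $5\le n\le26$, by Deng, Lu, Wei and Ye \cite{DLWY} and by Chen, Gao and Wu \cite{CGW}. Compactness can fail for $n\ge27$ \cite{DLW}, but it persists under a nonvanishing condition on the Weyl tensor \cite{LN2}. This paper treats the version with prescribed boundary mean curvature, formulated by A. Li and Y. Y. Li \cite{LL2}.

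Let $(M,g)$ be a smooth compact connected $n$-manifold with nonempty boundary. Let $A_g$ and $W_g$ be its Schouten and Weyl tensors, $\vec n$ the inward unit normal, $L=-\nabla\vec n$ the second fundamental form, $\mathring L$ its trace-free part, and $h_g=\tr L/(n-1)$. Put $\Gamma_2^+=\{\sigma_1>0,\sigma_2>0\}$. The Schouten tensor of $g_u=e^{-2u}g$ is
\[
A_u=A_g+\nabla^2u+du\otimes du-\tfrac12|\nabla u|^2g .
\]
Given $f>0$ and $c\ge0$, we consider
\begin{equation}\label{main}
\begin{cases}
\sigma_2^{1/2}(g^{-1}A_u)=fe^{-2u},\quad\lambda(A_u)\in\Gamma_2^+&\text{in }M,\\
\frac{\pa u}{\pa\vec n}=ce^{-u}-h_g&\text{on }\pa M,
\end{cases}
\end{equation}
under the assumption
\begin{equation}\label{adm}
\lambda(A_g)\in\Gamma_2^+\ \text{ on }M,\qquad h_g\ge0\ \text{ on }\pa M.
\end{equation}

For umbilic boundary there are existence results in \cite{JLL,SC,HS,LN1}. X. Chen and W. Wei \cite{CW} proved local boundary $C^2$ estimates without umbilicity. They then solved \eqref{main} for $n=3,4$ when $\pa M$ is \emph{totally non-umbilic}, that is, $\mathring L$ has no zero \cite[Theorem 1.2]{CW}. Their $C^0$ estimate uses that $\Gamma_2^+$ forces nonnegative Ricci curvature, which is false for $n\ge5$. We know of no earlier existence theorem of this kind for non-umbilic boundary in these dimensions. Our main result is the following.

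\begin{theorem}\label{T1}
Let $(M,g)$ satisfy \eqref{adm} and have totally non-umbilic boundary. Let $n\ge5$, and assume one of the following:
\begin{itemize}
\item[(i)] $n\le26$;
\item[(ii)] $g$ is locally conformally flat;
\item[(iii)] $|W_g|+|\nabla W_g|>0$ on $M$, including its boundary.
\end{itemize}
Then for all constants $f>0$ and $c\ge0$, the set of smooth solutions of \eqref{main} is nonempty and compact in $C^\infty(M)$.
\end{theorem}

For $n\ge5$, neither $\mathring L$ nor $W_g$ has a zero for a generic metric, so the theorem covers generic metrics satisfying \eqref{adm} in all these dimensions. It also covers bounded strictly mean convex domains of $\R^n$ without umbilic points, since the spherical metric on a small copy of such a domain satisfies \eqref{adm}. Ellipsoids with distinct axes are examples \cite[Section 2.3]{CW}.

In the first few dimensions we can weaken the hypotheses.

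\begin{theorem}\label{T2}
Let $5\le n\le8$ and assume only \eqref{adm}. Then \eqref{main} has a smooth solution for all constants $f>0$ and $c\ge0$. The solution set is compact unless $(M,g)$ is conformally a round hemisphere.
\end{theorem}

\begin{theorem}\label{T3}
Let $n=5$, assume \eqref{adm}, and let $\pa M$ be totally non-umbilic. Let $0\le c\in C^\infty(\pa M)$ and $0<f\in C^\infty(M)$, with $\pa f/\pa\vec n\ge0$ on $\pa M$. Then the set of smooth solutions of \eqref{main} is nonempty and compact.
\end{theorem}

One would like existence for constant data under \eqref{adm} alone. We do not prove this for $n\ge9$. The bound in (i) comes from interior blow-up, and it is the dimension at which compactness ends for closed manifolds.

We view a solution as a supersolution of the Yamabe equation and test the nonnegative defect against the generator of dilations. For closed manifolds this idea appears in \cite{CGW}; see also \cite{LN2}. The reduction to a quadratic form and the positive mass theorem follows the scheme of Khuri, Marques and Schoen \cite{KMS}, developed for the scalar boundary problem in \cite{Al,GKMW}. Two further ingredients are needed here. The first is the positivity of the quadratic form at a non-umbilic point, for every $c\ge0$ (Proposition \ref{Pbdry}). The second is a global test function, positive outside one bubble, which gives the rest of the solution a favorable sign (Proposition \ref{Pkey}). As a result we never need to show that blow-up points are isolated or simple.

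Section \ref{S2} studies the linearized problem on spheres and caps. Section \ref{S3} contains the blow-up analysis, and Section \ref{S4} the degree argument. The interior quadratic form is treated in Appendix \ref{App}.

\begin{convention}
From now on $n\ge5$, $a=\frac{n-2}2$, $m=n-1$, and $N=-\vec n$. Boundary terms are omitted when there is no boundary.
\end{convention}

\section{The linearized problem}\label{S2}

For a metric $\gamma$ put $J=\tr A_\gamma$ and $E=A_\gamma-\frac Jn\gamma$. If $\lambda(A_\gamma)\in\Gamma_2^+$, put $\F(\gamma)=\big(\frac8{n(n-1)}\sigma_2(\gamma^{-1}A_\gamma)\big)^{1/2}$. The unit sphere has $\F=1$, and
\begin{equation}\label{JF}
J^2=\tfrac{n^2}4\F^2+\tfrac n{n-1}|E|^2 .
\end{equation}
Fix a constant $c\ge0$. It is convenient to combine interior and boundary terms into measures:
\begin{gather*}
e_*(\gamma)=J\,dv+h\,d\sigma,\qquad e(\gamma)=(J-\tfrac n2)\,dv+(h-c)\,d\sigma,\\
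\D_\gamma\varphi=-\Delta\varphi\,dv+N\varphi\,d\sigma+a\varphi\,e_*(\gamma).
\end{gather*}
The operator $\D_\gamma$ is symmetric, and $\D_{U^{2/a}\gamma}\varphi=U\D_\gamma(U\varphi)$.

\subsection{A quadratic form}

Let $\HH=\R^n$ and $\theta_0=\pi/2$, or let $\HH=\{y_n\ge0\}$ and $\cot\theta_0=c$ with $0<\theta_0\le\pi/2$. Set
\[
r=|y|,\quad w=\frac{1+2y_n\cos\theta_0+r^2}{2\sin\theta_0},\quad g_0=w^{-2}g_{\rm E},\quad X=y\cdot\pa_y,\quad z=\frac{Xw}w-1 .
\]
Adding the point at infinity turns $(\HH,g_0)$ into the unit sphere, or into a cap of radius $\theta_0$. We have $e(g_0)=0$, $\Lie_Xg_0=-2zg_0$, and $z\to1$ at infinity.

For a symmetric matrix field $k$ let $g_0[k]=w^{-2}(I+k)$. We write $e'(k)$, $E(k)$, $\mathring L(k)$, $W(k)$ for the linearizations at $g_0$. The derivative $Xk$ is taken entrywise, and $|k|_j=\sum_{i\le j}r^i|\pa^ik|$. The next lemma is a form of the Pohozaev--Schoen identity.

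\begin{lemma}\label{Lpoh}
Let $k$ be small and compactly supported, $\gamma=g_0[k]$ and $S=w^{-2}Xk$. Then
\[
m\int z\,e(\gamma)=-\frac12\int\langle E_\gamma,S\rangle dv_\gamma-\frac1{4a}\int_{\pa\HH}\langle\mathring L_\gamma,S\rangle d\sigma_\gamma+\int O(|Xk|)\,|e(\gamma)| .
\]
In particular $\int z\,e'(k)=0$ for every compactly supported $k$.
\end{lemma}

\begin{proof}
The Bianchi and Codazzi equations give $\dv E=\frac mn dJ$ and $E(N,\cdot)=\frac1{2a}\dv\mathring L-dh$ along the boundary. Apply the divergence theorem to $E(X,\cdot)$, integrate by parts, and use $\Lie_X\gamma=-2z\gamma+S$.
\end{proof}

\begin{definition}
A Jacobi deformation of degree $d$ is a smooth field $k=H+\phi I$ on $\HH$ with $e'(k)=0$, where $H$ is a matrix polynomial of degree $d$ and $|\phi|\le C(1+r)^d$. We take $d=0$ if $H=0$.
\end{definition}

Schauder estimates give $|k|_j=O(r^d)$ at infinity. So for $2d<n-4$ the following integrals, taken with respect to $g_0$, converge:
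\[
\PP(k)=\int z|E(k)|^2+\frac12\int\langle E(k),Xk\rangle+\frac1{4a}\int_{\pa\HH}\langle\mathring L(k),Xk\rangle .
\]
Here matrices are read in the orthonormal frame $w\pa_{y_i}$. We write $\PP_R$ for the same integrals over $B_R=\{r\le R\}$.

Let $\mathcal N_d$ be the space of fields $\Lie_Yg_{\rm E}+pI$, where $Y$ and $p$ are homogeneous polynomials of degrees $d+1$ and $d$, and $Y$ is tangent to $\pa\HH$. We use the linearized Weyl--Schouten theorem \cite{GG}: a field with vanishing linearized Weyl tensor is locally of the form $\Lie_Yg_{\rm E}+pI$. For a homogeneous polynomial field, Taylor expansion makes $Y$ and $p$ homogeneous polynomials.

On the cap write $g_0=d\theta^2+\sin^2\theta\,g_{\Sp^m}$ and $N=\pa_\theta$. For $k=-2vI$ put $q=\pa_\theta v-v\cot\theta$. Then $e'(k)$ has interior density $\Delta v+nv$ and boundary density $-q$. If $\Delta v+nv=0$, then $E=\nabla^2v+vg_0$ is a trace-free Codazzi tensor. If moreover $v$ is a function of $\theta$ times a spherical harmonic $Y_l$ with eigenvalue $\lambda_l=l(l+m-1)$, then
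\begin{equation}\label{ode}
\Big(\frac v{\sin\theta}\Big)'=\frac q{\sin\theta},\quad(q\sin^n\theta)'=(\lambda_l-m)v\sin^{n-2}\theta,\quad(E_{NN}\sin^n\theta)'=\lambda_lq\sin^{n-2}\theta .
\end{equation}
Thus for $l\ge2$ the regular solution $v\sim\theta^lY_l$ has positive radial factors in each of $v$, $q$ and $E_{NN}$. For $l=0$ we have $v=\cos\theta$ and $q\ne0$. For $l=1$ we have $v=Y_1\sin\theta$, $q=0$ and $E=0$.

\begin{lemma}\label{Lker}
Let $k=\phi I$ be a bounded Jacobi deformation with $\phi(0)=0$. Suppose that the gradient of $\phi$ vanishes at $0$; if $\pa\HH\ne\emptyset$, suppose this only of the tangential gradient. Then $\phi=0$.
\end{lemma}

\begin{proof}
The singularity at infinity is removable. So $\phi$ is a first eigenfunction on the sphere, or $Y_1\sin\theta$ on the cap. In both cases the given data determine it.
\end{proof}

\subsection{Positivity}

\begin{proposition}\label{Pbdry}
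Let $\HH$ be the half-space, $n\ge7$ and $c\ge0$. Let $k$ be a Jacobi deformation with $H=2y_n\Lambda$, where $\Lambda\ne0$ is a trace-free symmetric $m\times m$ matrix. Then $\PP(k)>0$.
\end{proposition}

\begin{proof}
We have $H=\Lie_Yg_{\rm E}$ for $Y=y_n\Lambda y'-\frac12\Lambda(y',y')\mathbf e_n$. So $k$ represents $\Lie_Yg_0-2vg_0$, with $|v|_j=O(r)$ at infinity. In particular $v\in H^2$ on the cap, because $n\ge7$. Along the boundary $Y=\beta N$. In the coordinates $(x',z)$ of the unit sphere $\Sp^m$,
\[
\beta=\frac{\sin\theta_0}2\,\frac{\Lambda(x',x')}{1-z}.
\]
By the variation formula for mean curvature, $e'(k)=0$ reads
\begin{equation}\label{bvp}
\Delta v+nv=0,\qquad q=-\frac{(\Delta_{\Sp^m}+m)\beta}{m\sin^2\theta_0}\quad\text{at }\theta=\theta_0 .
\end{equation}
For $l\ge2$ take $Y_l=\Lambda(x',x')C_{l-2}^{(m+3)/2}(z)$, where $C$ denotes a Gegenbauer polynomial. The three-term recurrence gives
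\begin{equation}\label{three}
\int_{\Sp^m}zY_lY_{l'}\ge0\qquad\text{for all }l,l' .
\end{equation}
All derivatives of $(1-z)^{-1}$ are positive, so Rodrigues' formula gives $\beta=\sum\beta_lY_l$ with every $\beta_l>0$. We may discard the $l=1$ part of $v$, which does not affect $E$. Then \eqref{ode} and \eqref{bvp} show that, on the boundary, $v$, $q$ and $E_{NN}$ are also series in the $Y_l$ with positive coefficients.

Since $XH=H$ and $H=0$ on the boundary,
\[
\PP(k)=\int z|E|^2+\int\langle E,\nabla Y\rangle,\qquad E=\nabla^2v+vg_0 .
\]
The partial sums of $v$ are orthogonal projections in $H^2$, and they converge there. We may therefore evaluate both integrals on these smooth solutions and pass to the limit. The second integral equals $\int_\pa E_{NN}\beta$, which is positive and increases with the partial sum.

For the first integral, note that $E^2-\frac12|E|^2g_0$ is divergence free. On the boundary, $E(N,\cdot)=dq$ in tangential directions, and the tangential part of $E$ is the endomorphism $E^\top=\sin^{-2}\theta_0\,(\nabla^2_{\Sp^m}v+v)+cq$. It satisfies
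\[
\tr E^\top=-E_{NN},\qquad\dv E^\top=-dE_{NN}-2ac\,dq .
\]
Using $\dv_\pa X=-mz$, we obtain
\[
a\int z|E|^2=\int_\pa\big(E_{NN}Xq+dq(E^\top X)\big)=a\int_\pa zq\,(2E_{NN}+mcq).
\]
This is nonnegative by \eqref{three} and $c\ge0$.
\end{proof}

The interior counterpart below corresponds to the positivity results behind \cite{DLWY,CGW}. We prove it in Appendix \ref{App}, in the form that we need.

\begin{proposition}\label{Pint}
Let $\HH=\R^n$, and let $k$ be a Jacobi deformation of degree $d<\frac{n-4}2$ with $H\notin\bigoplus_j\mathcal N_j$. If $n\le26$ or $d\le3$, then $\PP(k)>0$.
\end{proposition}

\subsection{Deformations of large degree}

\begin{lemma}\label{Ldeg}
Let $k$ be a Jacobi deformation of degree $d$ with $n-4\le2d\le n-2$. If $E(k)\in L^2(g_0)$, then the top part $H_d$ of $H$ lies in $\mathcal N_d$. The same holds if the two densities of $e'(k)$ are linear functions of $y$ instead of zero.
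\end{lemma}

\begin{proof}
Along a sequence $\rho\to\infty$, the fields $\rho^{-d}k(\rho\,\cdot)$ converge on $\HH\setminus\{0\}$ to $k_\infty=H_d+\phi_\infty I$, with $|\phi_\infty|\le Cr^d$. The rescaled backgrounds converge to a multiple of the flat metric $g_\flat=r^{-4}g_{\rm E}=|d\hat y|^2$, where $\hat y=y/r^2$. The integral of $|E|^2$ over an annulus scales by $\rho^{2d+4-n}\ge1$, and it tends to zero. Linear densities in $e'(k)$ disappear in the limit. Hence the linearized Ricci and mean curvatures of $k_\infty$ at $g_\flat$ vanish.

The linearized curvature tensor is then the linearized Weyl tensor of $H_d$, which is zero if $d=1$. By the Bianchi identity it is divergence free, and its $\hat y$-components are harmonic. These components are rational, hence harmonic on $\R^n\setminus\{0\}$, and they are homogeneous of degree $-d-2$. So they vanish if $d+2<n-2$. The only other case is $n=6$, $d=2$. Then the tensor is $|\hat y|^{-4}$ times a constant tensor, and the divergence condition makes it zero.

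Thus $H_d=\Lie_Yg_{\rm E}+pI$, and $k_\infty$ represents $\Lie_Yg_\flat-2vg_\flat$. Ricci flatness makes $v$ affine in $\hat y$. Since $|v|\le C|\hat y|^{-d}$, we get $v=0$. If there is a boundary, the mean curvature condition now says that $Y^n/r^2$ is harmonic in $\hat y'\in\R^{n-1}\setminus\{0\}$. Its degree is $1-d>3-n$. So it vanishes if $d\ge2$, and it is constant if $d=1$. In the latter case we make $Y$ tangent by subtracting a multiple of the conformal Killing field $r^2\mathbf e_n-2y_ny$.
\end{proof}

\section{Blow up analysis}\label{S3}

In this section $\lambda(A_g)\in\Gamma_2^+$ and $h_g=0$; Lemma \ref{Lmin} reduces \eqref{adm} to this case. Put $b=\F(g)$ and absorb a dimensional constant into $f$. For $t\in[0,1]$ consider
\begin{equation}\label{fam}
\F(g_u)=f+tbe^{2u},\quad\lambda(A_u)\in\Gamma_2^+\ \text{ in }M,\qquad h_{g_u}=c\ \text{ on }\pa M .
\end{equation}

\begin{theorem}\label{TC0}
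Assume the hypotheses of Theorem \ref{T1}, \ref{T2} or \ref{T3}, and that $M$ is not conformally a hemisphere. Then all solutions of \eqref{fam} satisfy $u\ge-C$, uniformly in $t$.
\end{theorem}

\subsection{Prior results}

\begin{theorem}[{\cite[Theorem 1.4]{JLL}, \cite[Theorem 1.1]{CW}}]\label{Tloc}
Let $f,f_0,c\ge0$ be smooth. In a relatively open subset of $M$, suppose that $\sigma_2^{1/2}(g^{-1}A_u)=fe^{-2u}+f_0$, $\lambda(A_u)\in\Gamma_2^+$ and $h_{g_u}=c$. A lower bound for $u$ gives local bounds for $\nabla u$. If also $u$ is bounded above and the right side is bounded away from zero, then $\nabla^2u$ is locally bounded. These estimates hold up to $\pa M$ and are uniform under smooth bounds on $g,f,f_0,c$.
\end{theorem}

Higher derivatives are then bounded by the Evans--Krylov, Lieberman--Trudinger \cite{LT} and Schauder estimates.

\begin{theorem}[\cite{LL1,LL2}]\label{Tliou}
A smooth metric $e^{-2u}g_{\rm E}$ on $\HH$ with $\lambda(A)\in\Gamma_2^+$, $\F=1$ and $h=c$ is the pullback of $g_0$ by a dilation and a translation preserving $\HH$.
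\end{theorem}

\begin{theorem}[Positive mass theorem \cite{SY1,SY2,BW}; see also \cite{LP}]\label{Tpmt}
Consider a closed manifold with positive conformal Laplacian. Suppose that it is Euclidean near $\xi$, or that $n=5$ and conformal normal coordinates are used at $\xi$. Then its normalized Green function is $|x|^{2-n}+\mm+o(1)$ with $\mm\ge0$.
\end{theorem}

\subsection{Rescaling}\label{Sresc}

Until Subsection \ref{Sfive}, $c$ is constant and, after scaling, $f=1$. Suppose that $u_i$ solves \eqref{fam} with $t=t_i$, and that $\min u_i=u_i(x_i)\to-\infty$. We pass to subsequences freely. Rescale by $e^{u_i(x_i)}$ and apply Theorems \ref{Tloc} and \ref{Tliou}. There are two cases; $\ell_0>0$ denotes a small fixed number.

\emph{Case I: $e^{-u_i(x_i)}d(x_i,\pa M)\to\infty$.} Put $\HH=\R^n$, $\xi_i=x_i$ and $\ell_i=\ell_0\,d(x_i,\pa M)$. We allow $\ell_i\to0$.

\emph{Case II: this quantity is bounded.} The limit lives on the half-space $\HH$, and its boundary restriction has a nondegenerate minimum. Let $\xi_i$ be the corresponding local minimum of $u_i|_{\pa M}$, and put $\ell_i=\ell_0$.

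Fix a complement $\mathcal V_d$ of $\mathcal N_d$ among the homogeneous fields of degree $d$. We can take $\mathcal V_1=0$ in Case I and $\mathcal V_1=\{y_n\Lambda:\tr\Lambda=0\}$ in Case II. Start from normal or Fermi coordinates $x$ at $\xi_i$. For $d=2,\dots,\lfloor a\rfloor$ in turn, a change $x\mapsto x+Y(x)$ and a conformal change remove the $\mathcal N_d$-part of the Taylor term of degree $d$. This gives functions $\varpi_i=O(|x|^2)$ and coordinates, all with uniform smooth bounds, in which
\[
e^{2\varpi_i}g=I+\sum_{1\le d\le a}H_{i,d}(x)+O(|x|^{\lfloor a\rfloor+1}),\qquad H_{i,d}\in\mathcal V_d .
\]
In Case II, $H_{i,1}=-2x_n\mathring L(\xi_i)$. Set
\[
\ve_i=\frac{e^{u_i(\xi_i)}}{w(0)},\quad y=\frac x{\ve_i},\quad g_i=\ve_i^{-2}e^{2\varpi_i}g,\quad R_i=\frac{\ell_i}{\ve_i}\to\infty,\quad\tau_i=t_i\ve_i^2 .
\]
Then $\tilde g_i:=g_{u_i}=g_0[k_i]$, where $I+k_i=(1+\phi_i)g_i$ and $k_i\to0$ in $C^\infty_{\rm loc}(\HH)$. The functions $\phi_i$ satisfy the vanishing conditions at $0$ of Lemma \ref{Lker}. Define
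\[
\omega(r)=\omega_i(r)=\sum_{1\le d\le a}|H_{i,d}|(\ve_ir)^d+(r/R_i)^{a+1/4}.
\]
On $B_{R_i}$ we have $|g_i-I|_j\le C\omega\le C$. For $r\ge R_i/2$ we have $\omega\ge1/C$.

Extend $r$ from $B_{R_i}$ to a function on $M$ that exceeds $R_i$ outside this ball, is comparable to $d_{g_i}(\xi_i,\cdot)$, and satisfies $|\nabla^jr|\le Cr^{1-j}$. In Case II extend $y_n$ by a cutoff. This extends $w$ and $z=(r^2-1)/(2w\sin\theta_0)$ to $M$.

\subsection{Green function and mass}

Fix $R\ge R_0$, where $R_0$ is large. In what follows $C$ and $c_0>0$ are independent of $R$ and $i$, and all statements hold for $i$ large depending on $R$. Cut off $g_i-I$ to obtain a metric $g_i'$ that is Euclidean on $B_{R/2}$ and equals $g_i$ outside $B_R$.

The operator $\D_g$ is positive, and its Green kernel is comparable to $d^{2-n}$. By conformal covariance this holds uniformly for $g_i$. It also holds for $g_i'$, by De Giorgi--Nash--Moser theory. Indeed, in the original scale the cutoff changes the metric by $o(1)$ in $L^\infty$, $J$ by $o(1)$ in $L^{n-1}$, and $h$ by $o(1)$ in $L^n$. Dyadic summation gives, for $r(x)\ge R/4$ and with respect to $g_i$,
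\begin{equation}\label{conv}
\int_{r\ge R/2}d(x,\cdot)^{2-n}r^{\beta-n}(dv+r\,d\sigma)\le Cr(x)^{2-n}\begin{cases}r(x)^\beta,&0<\beta<n-2,\\R^{-1},&\beta=-1.\end{cases}
\end{equation}

Let $G=r^{2-n}+\mm+O(r)$ be the Green function of $\D_{g_i'}$ with pole $\xi_i$. Away from the pole, $\D_{g_i'}r^{2-n}$ is supported in $\{r\ge R/2\}$ and is $O(\omega r^{-n})(dv+r\,d\sigma)$. By \eqref{conv} and Schauder estimates,
\begin{equation}\label{Gest}
C^{-1}\le r^{n-2}G\le C,\qquad|r^{n-2}G-1|_j\le C\min(1,\omega)\quad\text{for }r\ge R/4 .
\end{equation}

\begin{lemma}\label{Lmass}
We have $\mm\ge c_0R_i^{2-n}$.
\end{lemma}

\begin{proof}
We use doubling, as in \cite{ABL}. Make the boundary minimal by a conformal change that is trivial near $\xi_i$, and double $M$. By \cite[Section 3]{Mi}, the doubled metric is a uniform limit of smooth metrics with bounded scalar curvature, which agree with it near $\xi_i$ and outside shrinking collars. Their Green functions converge, so Theorem \ref{Tpmt} applies to the double.

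In Case I the Green function of the double restricts to $\frac12(G+G^D)$, where $G^D$ is the Dirichlet Green function. Hence $2\mm\ge(G-G^D)(\xi_i)$. The function $G-G^D$ is a positive solution of the conformal Laplace equation and is at least $r^{2-n}/C$ on $\pa M$. The weak Harnack inequality at the nearest boundary point, followed by a Harnack chain, gives the claim.

In Case II doubling gives $\mm\ge0$. We improve this by the perturbation used in the rigidity part of \cite{SY1}. Work in the original scale, where the claim is $\mm\ge c_0$. By \eqref{Gest}, $G$ converges away from $\xi=\lim\xi_i$ to the Green function $G_\infty$ of a metric $g_\infty\in[g]$. Suppose that $G_\infty^{2/a}g_\infty$ is Ricci flat with totally geodesic boundary. Its double is complete with asymptotic volume ratio one, so it is $\R^n$ by Bishop's theorem. Then $M$ is conformally a hemisphere, which we have excluded.

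At a scalar-flat metric with minimal boundary, the first variation of $\int e_*$ in a direction $S$ is a nonzero multiple of $\int\langle\mathrm{Ric},S\rangle+\int_\pa\langle L,S\rangle$. Hence there is a symmetric tensor $S$, supported away from $\xi$, with
\[
\int G_\infty(\D_{g_\infty+sS}-\D_{g_\infty})G_\infty=-s+O(s^2).
\]
Let $G^s$ and $\mm^s$ belong to $g_i'+sS$. Green's identity gives
\[
\mm-\mm^s=C_n\int G\,(\D_{g_i'+sS}-\D_{g_i'})G^s,\qquad C_n>0 .
\]
As $i\to\infty$ the right side tends to $-C_ns+O(s^2)$. Fix a small $s<0$ and use $\mm^s\ge0$.
\end{proof}

\subsection{The key inequality}

Let $\kappa=r^2/w$, and put
\[
g_*=G^{2/a}g_i',\qquad\hat g=\kappa^2g_*,\qquad\mu=r\,dv_{\hat g}+d\sigma_{\hat g}.
\]
Then $e_*(g_*)=0$. In the chart, $g_*=r^{-4}(I+\hat k)$ and $\hat g=g_0[\hat k]$, with $|\hat k|_j\le C\omega$ for $r\ge R/4$. Also
\begin{equation}\label{mu}
\mu(\{\rho\le r\le2\rho\})\le C\rho^{1-n},\qquad\int_{r\ge R}\omega^2\mu\le C\omega(R)^2R^{1-n}.
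\end{equation}

On $\Omega=\{r\ge R\}$ write $\tilde g_i=\varphi^{2/a}\hat g$ and $\psi=\varphi-1$. With $p=\frac{n+2}{n-2}$ and $p'=\frac n{n-2}$, set
\[
\mathcal B=a\big(\tfrac n2p\,dv_{\hat g}+cp'\,d\sigma_{\hat g}\big),\qquad\A=\D_{\hat g}-\mathcal B .
\]
The conformal change formula becomes
\begin{equation}\label{lin}
\A\psi=a\big(\nu-e(\hat g)\big),\qquad\nu=\big[\tilde J\varphi^p-\tfrac n2(1+p\psi)\big]dv_{\hat g}+c\big[\varphi^{p'}-1-p'\psi\big]d\sigma_{\hat g}.
\end{equation}
By convexity, \eqref{JF} and $c\ge0$,
\begin{equation}\label{nu}
\nu\ge(\tilde J-\tfrac n2)\varphi^p\,dv_{\hat g}\ge0 .
\end{equation}
No upper bound for $\varphi$ is needed here. Let $\zeta$ be a cutoff function of $r/R$, equal to $0$ for $r\le\frac54R$ and to $1$ for $r\ge\frac74R$. Put $\Theta=\omega(R)+\sup_{R\le r\le3R}|k_i|_2$.

\begin{proposition}\label{Pkey}
For fixed $R\ge R_0$ and $i\to\infty$,
\begin{equation}\label{key}
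\PP_R(k_i)+c_0\Big(\int\zeta\nu+R_i^{2-n}+\tau_i\Big)\le C\Theta^2R^{2-n}+o\big(\|k_i\|^2_{C^2(B_{3R})}\big).
\end{equation}
Moreover $\zeta\psi=\psi_1+\psi_2$ on $\Omega$, where
\begin{equation}\label{split}
|\psi_1|\le C(\Theta+\omega),\qquad\psi_2\ge0,\qquad\int_\Omega\psi_2\,\mu\le C\int\zeta\nu .
\end{equation}
\end{proposition}

\begin{proof}
We write $\approx$ for equality up to $O(\Theta^2R^{2-n})$.

\emph{Step 1: the test function.} For any metric $\gamma$ write
\[
e(\kappa^2\gamma)=\kappa^{2a}e_*(\gamma)+T(\gamma).
\]
The interior density of $T(\gamma)$ contains at most first derivatives of $\gamma$, and its boundary density contains none. Both $\kappa$ and $z$ are smooth functions of $\hat y=y/r^2$ near $\hat y=0$. Further, $T(g_\flat)=0$ and $\pa_{\hat y}\hat k=O(\omega r)$. This estimates $e(\hat g)=T(g_*)$. The measure $\A z$ has the same structure, and the model operator $\A_0\psi=2e'(\psi I)$ annihilates $z$. Therefore
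\begin{equation}\label{small}
|e(\hat g)|+|\A z|\le C\min(1,\omega)\,\mu\qquad\text{on }\Omega .
\end{equation}
Outside the chart, this follows from \eqref{Gest} and the fact that $\kappa$ and $z$ differ from constants by $O(1/r)$ in the norm $|\cdot|_2$.

On $\Omega$ we have $\hat g=U^{2/a}g_i$, with $U$ comparable to $r^{2-n}$. Let $\mathcal G$ be the integral operator on $\Omega$ whose kernel is the Green kernel of $g_i$ divided by $U(x)U(x')$. By \eqref{conv}, $\mathcal G\mu\le C/R$ and $\mathcal G(\omega\mu)\le C\omega/R$. Since $0\le\mathcal B\le C\mu$, the series $\K=\sum_{j\ge0}(\mathcal G\mathcal B)^j\mathcal G$ converges for $R\ge R_0$. It is positive and symmetric, and
\[
\K\mu\le C/R,\qquad\K(\omega\mu)\le C\omega/R .
\]
It is a right inverse of $\A$ in $\{r>R\}$, and a left inverse on functions vanishing near $\{r=R\}$. By \eqref{lin},
\[
\A(\zeta\psi)=a\zeta\nu-a\zeta e(\hat g)+O(\Theta R)\mu .
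\]
This gives \eqref{split} with $\psi_2=a\K(\zeta\nu)$.

Put $Z=z-\K(\A z)$. Then $\A Z=0$ and $|Z-z|\le C\min(1,\omega)/R$, so $Z\ge\frac12$. Elliptic estimates give $|Z-z|_1\le C\omega$ on the support of $d\zeta$, which contains the support of $\A(\zeta Z)$. Test \eqref{lin} with $\zeta Z$. Using \eqref{mu} and \eqref{small}, we find
\begin{equation}\label{s1}
\int\zeta Z\nu\approx\int\zeta z\,e(\hat g)+\frac1a\int\psi\,\A_0(\zeta z).
\end{equation}

\emph{Step 2: the mass.} For $k$ vanishing at large $r$, put $\Phi(k)=\int\zeta z\,e'(k)$. By Lemma \ref{Lpoh}, $\Phi(k)$ depends only on the values of $k$ on $\{R\le r\le2R\}$. So $\Phi$ is defined for every $k$, and $|\Phi(k)|\le CR^{2-n}\sup_{R\le r\le3R}|k|_2$. The last term of \eqref{s1} equals $\Phi(\frac2a\psi I)$.

Let $\bar k$ be $\hat k$ cut off between $R_i/2$ and $R_i$. Let $e_*'$ and $T'$ be the linearizations at $g_\flat$. Taylor's formula and $e_*(g_*)=0$ give, for $r\ge R/4$,
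\begin{equation}\label{tay}
|e_*'(\bar k)|\le C\omega^2r\mu,\qquad|e(\hat g)-T'(\bar k)|\le C\omega^2\mu .
\end{equation}
These bounds remain true for $r\ge R_i/2$, since $\omega\ge1/C$ there. Now $e'=\kappa^{2a}e_*'+T'$, and $z\kappa^{2a}=\kappa_0+O(1/r)$ with a constant $\kappa_0>0$. Hence
\[
\int\zeta z\,e(\hat g)\approx\Phi(\hat k)-\kappa_0\int\zeta\,e_*'(\bar k).
\]
By \eqref{tay} we may replace $\zeta$ in the last integral by $\zeta_1=\zeta(4\,\cdot)$. Since $\int e_*'(k)=0$ for $k$ compactly supported in $\HH\setminus\{0\}$, the new integral depends only on the values of $\bar k$ on $\{R/4\le r\le R/2\}$. There $\bar k=\frac2a\gamma_1I+O(\omega^2)$, where $\gamma_1=r^{n-2}G-1$ has spherical (or hemispherical) mean $\mm|\hat y|^{2-n}$. Thus
\[
\int\zeta\,e_*'(\bar k)\approx\frac1a\int\nabla\zeta_1\cdot\nabla\gamma_1\,d\hat y=2|\Sp^{n-1}\cap\HH|\,\mm .
\]
On $\{R\le r\le3R\}$ we have $k_i=\hat k+\frac2a\psi I+O(\Theta^2)$. So \eqref{s1} and Lemma \ref{Lmass} yield
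\begin{equation}\label{s2}
\frac12\int\zeta\nu+c_0R_i^{2-n}\le\Phi(k_i)+C\Theta^2R^{2-n}.
\end{equation}

\emph{Step 3: the bubble.} Cut off $k_i$ between $2R$ and $3R$, and let $\gamma$ be the resulting metric on $\HH$. Then
\[
\Phi(k_i)\approx\int z\,e(\gamma)-\int(1-\zeta)z\,e(\tilde g_i).
\]
The measure $e(\tilde g_i)$ is nonnegative and has no boundary part. Write $\|k_i\|=\|k_i\|_{C^2(B_{3R})}$. By \eqref{JF}, the density of $e(\tilde g_i)$ on $B_R$ is
\[
\tfrac1m|E(k_i)|^2+\tfrac n2b(\xi_i)\tau_iw^2+o(\|k_i\|^2+\tau_i).
\]
Apply Lemma \ref{Lpoh} to $\gamma$. The part of its right side coming from $\{R\le r\le3R\}$ is $O(\Theta^2R^{2-n})$. As $z>0$ for $r\ge R$, we obtain
\[
m\Phi(k_i)\le-\PP_R(k_i)-\frac{mn}2b(\xi_i)\tau_i\int_{B_R}zw^2+C\Theta^2R^{2-n}+o(\|k_i\|^2+\tau_i).
\]
Integrating $\dv(w^2X)$ gives $a\int zw^2=\int w^2\in(0,\infty)$, since $n\ge5$. So $\int_{B_R}zw^2\ge c_0$ for $R\ge R_0$. Together with \eqref{s2} this proves \eqref{key}.
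\end{proof}

\subsection{Compactness for constant data}\label{Scomp}

We now prove Theorem \ref{TC0} for constant $f$ and $c$. Let
\[
\delta_i=\omega_i(1)+R_i^{-a}+\sqrt{\tau_i}+\|k_i\|_{C^2(B_{3R_0})}\to0 .
\]
We may assume that $\ve_i^jH_{i,j}/\delta_i\to H_j\in\mathcal V_j$. Put $H=\sum H_j$ and $d=\deg H$. Then $(g_i-I)/\delta_i\to H$ and $\omega_i/\delta_i\to\sum|H_j|r^j$ locally.

First take $R=R_0$. By \eqref{key}, $\int\zeta\nu\le C\delta_i^2$. By \eqref{split} and \eqref{Gest}, $\phi_i/\delta_i$ is bounded in $L^1_{\rm loc}(\HH)$. Subtract the equations of $g_0$ from those of $\tilde g_i$. Since $k_i\to0$ smoothly on compact sets, the result is a linear elliptic oblique problem for $\phi_i$, with smoothly convergent coefficients and data that are $O(\delta_i)$ in every local norm. Therefore
\[
k_i/\delta_i\to k=H+\phi I\quad\text{in }C^\infty_{\rm loc}(\HH),\qquad e'(k)=0 .
\]
As $\psi_2/\delta_i\to0$ in $L^1_{\rm loc}$, \eqref{split} gives $|\phi|\le C(1+r)^d$. So $k$ is a Jacobi deformation. By \eqref{nu}, \eqref{JF} and Fatou's lemma, $E(k)\in L^2$. Since $\mathcal V_d\cap\mathcal N_d=0$, Lemma \ref{Ldeg} shows that $2d<n-4$.

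Now divide \eqref{key} by $\delta_i^2$ and let $i\to\infty$, for any fixed $R\ge R_0$. The right side is at most $CR^{2d+2-n}$ in the limit. Letting $R\to\infty$ gives
\begin{equation}\label{final}
\PP(k)+c_0\limsup_{i\to\infty}\frac{R_i^{2-n}+\tau_i}{\delta_i^2}\le0 .
\end{equation}

If $H=0$, then $k=0$ by Lemma \ref{Lker}. The definition of $\delta_i$ then gives $(R_i^{-a}+\sqrt{\tau_i})/\delta_i\to1$, which contradicts \eqref{final}. So $H\ne0$, and it remains to show that $\PP(k)>0$.

In Case II we have $d=1$. For $n\le8$ this follows from $2d<n-4$. For totally non-umbilic boundary it follows from $\delta_i\ge c_0\ve_i$. Hence $n\ge7$, and Proposition \ref{Pbdry} applies.

In Case I, Proposition \ref{Pint} applies directly if $n\le26$. Let $n\ge27$. Under (iii), $|H_{i,2}|+|H_{i,3}|\ge c_0$, so $\delta_i\ge c_0\ve_i^3$ and $d\le3$; the proposition applies again. Under (ii), the lowest nonzero $H_{i,j}$ would have zero linearized Weyl tensor and would lie in $\mathcal N_j$. So all $H_{i,j}$ vanish, and $H\ne0$ cannot occur. This completes the proof.\qed

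\subsection{Nonconstant data in dimension five}\label{Sfive}

Assume the hypotheses of Theorem \ref{T3}. Multiply each solution metric by a constant so that $f(\xi_i)=1$. In Case II, use the model and the measure $e$ that belong to $c_i=c(\xi_i)$; the estimates above are uniform because $c_i$ is bounded. In Case I put $c_i=0$ and use conformal normal coordinates \cite{LP}, with determinant $1+O(|x|^5)$. Take
\[
\eta=1/R_i,\qquad\omega=\eta r,\qquad R=R_0,\qquad\delta_i=\eta+\|k_i\|_{C^2(B_{3R_0})}.
\]
Then $\tau_i\le C\eta^2$ and $|f-1|+|c-c_i|\le C\min(1,\omega)$.

In $\mathcal B$ and $\nu$, replace $\frac n2$ by $\frac n2f$ and use the function $c$. In \eqref{lin}, $e(\hat g)$ is then replaced by $e(\hat g)-\varsigma$, where $\varsigma=\frac n2(f-1)dv+(c-c_i)d\sigma$. Estimates \eqref{nu}, \eqref{small} and \eqref{split} keep their form. In Step 3, $e(\tilde g_i)=\varsigma+O(\delta_i^2)\,dv$ on $B_{2R}$, and $\int z\,e(\gamma)=O(\delta_i^2)$. The two contributions of $\varsigma$ have weights $\zeta$ and $1-\zeta$. Adding them and using Taylor's formula and \eqref{mu}, we get
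\[
\frac12\int\zeta\nu+\ve_i\int_\HH z\Big(\frac n2\nabla f(\xi_i)\cdot y\,dv_{g_0}+\nabla c(\xi_i)\cdot y\,d\sigma_{g_0}\Big)\le C\delta_i^2 .
\]
By oddness, the second integral vanishes in Case I and equals $\frac n2\pa_{\vec n}f(\xi_i)\int zy_n$ in Case II. This is nonnegative, because $n\int zy_n=\int y_n$. Hence $\int\zeta\nu\le C\delta_i^2$.

As in Subsection \ref{Scomp}, $k_i/\delta_i$ converges to some $k$ of at most linear growth, with $E(k)\in L^2$. The densities of $e'(k)$ are now linear functions. If $\eta=o(\delta_i)$, then $k=\phi I$ is a bounded Jacobi deformation, so $k=0$, contrary to the definition of $\delta_i$. Thus $\delta_i\le C\eta$. In Case II it follows that $0\ne H\in\mathcal V_1$, which contradicts Lemma \ref{Ldeg}.

In Case I we compare spherical means with the Green function, as is done in \cite{CGW}. Put $x=\eta y$, $\rho=|x|$ and $\check g=\eta^2g_i$, and write $\tilde g_i=e^{-2v}\check g$. A bar denotes the mean over $\{\rho=\text{const}\}$, and $\top$ refers to these spheres. The Schouten tensor $B$ of $\tilde g_i$ satisfies
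\begin{align*}
B_{\rho\rho}&=v_{\rho\rho}+\tfrac12v_\rho^2-\tfrac12|\nabla^\top v|^2+\check A_{\rho\rho},\\
\tr^\top B&=\Delta^\top v+\big(\tfrac4\rho+O(\rho^4)\big)v_\rho-2v_\rho^2-|\nabla^\top v|^2+\tr^\top\check A .
\end{align*}
Since $\check A(0)=0$, the curvature terms have means $O(\rho^2)$. Averaging $\tr^\top B>0$ gives $\overline{|\nabla v|^2}\le C\rho^{-2}$. G\aa rding's inequality with $(-\frac32,1,1,1,1)\in\pa\Gamma_2^+$ gives $B_{\rho\rho}+\frac38\tr^\top B\ge0$. Averaging this and using Jensen's inequality, we find
\[
\bar v''+\frac3{2\rho}\bar v'-\frac14(\bar v')^2\ge-C\rho^2 .
\]
In terms of $s=\sqrt\rho$ and $\Psi=(\rho^2e^{-\bar v}/2\eta)^{1/4}$, this says $\Psi_{ss}\le Cs^6\Psi$.

Where $r$ is comparable to $\eta^{-1/3}$, \eqref{split} shows that $\psi\ge-C\eta^{2/3}$ and that $|\psi|$ has average $O(\eta^{2/3})$. So $\Psi=1+O(\eta^{2/3})$ at two points $s_1<s_2$, with $s_1$ and $s_2-s_1$ comparable to $\eta^{1/3}$. For $s\ge s_2$, $\Psi$ lies below the solution of $\Psi_{ss}=Cs^6\Psi$ with the same two values. Hence, for fixed small $\rho$,
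\[
\limsup_{i\to\infty}\Psi\le1+C\rho^4 .
\]
On the other hand, the Green function of $\check g$ is $\check G=\rho^{-3}+\check\mm+O(\rho^{1/2})$, and $\check\mm\ge c_0$ by the Case I argument in Lemma \ref{Lmass}. Since $\D_{\check g}e^{-3v/2}\ge0$, the maximum principle outside $B_{\eta^{-1/3}}$ gives $e^{-3v/2}\ge(1-o(1))(2\eta)^{3/2}\check G$. Thus $\liminf\Psi\ge1+c_0\rho^3$ for small $\rho$. The two bounds are incompatible, and Theorem \ref{TC0} is proved.\qed

\section{Existence of conformal metrics: Proof of Theorems \ref{T1}--\ref{T3}}\label{S4}

The following reduction is contained in \cite[Proposition 3.1]{CW}. We give a direct proof.

\begin{lemma}\label{Lmin}
Under \eqref{adm}, some conformal metric has $\lambda(A)\in\Gamma_2^+$ and $h=0$.
\end{lemma}

\begin{proof}
In a boundary collar let $\alpha=h_g(x')e^{-x_n/\delta}$ and $u=\delta\alpha$, cut off where it is exponentially small. Then $h_{g_u}=0$ and $A_u=A_g+B+\frac\alpha\delta dx_n^2$. Since $h_g\ge0$ implies $|\nabla h_g|\le C\sqrt{h_g}$, we have $|B|\le C(\sqrt\alpha+\delta)$. Also
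\[
\tr^\top B=m\alpha(h_g-\tfrac\alpha2)+O(\delta)\ge-C\delta .
\]
Where $\alpha$ is below a small fixed constant, $A_g+B$ is admissible, and hence so is $A_u$. Elsewhere $\sigma_1(A_u)$ and $\sigma_2(A_u)=\sigma_2(A_g+B)+\frac\alpha\delta\tr^\top(A_g+B)$ are positive for small $\delta$, because $\tr^\top A_g>0$.
\end{proof}

If $M$ is conformally a hemisphere, only Theorem \ref{T2} is concerned, and a spherical cap solves the problem. Otherwise assume $h_g=0$. As in \cite{SC,CW}, we use a path with a nonlocal term. Let $\bar u$ be the mean of $u$ over $M$. For $s\in[0,1]$ and $\lambda(A_u)\in\Gamma_2^+$, consider
\begin{equation}\label{path}
e^{-2u}\F(g_u)=s^2fe^{-2u}+(1-s)be^{-2\bar u}\ \text{ in }M,\qquad\frac{\pa u}{\pa\vec n}=sce^{-u}\ \text{ on }\pa M .
\end{equation}
At $s=1$ this is \eqref{main}.

\emph{Step 1: a priori estimates.} At a maximum of $u$ we have $\nabla u=0$ and $\nabla^2u\le0$. This is true also on the boundary, because $\pa u/\pa\vec n\ge0$. Hence $t:=(1-s)e^{-2\bar u}\le1$. For $s>0$ the function $u-\log s$ solves \eqref{fam}. By Theorems \ref{TC0} and \ref{Tloc}, $se^{-u}\le C$ and $|\nabla u|\le C$. Together with $t\le1$, this gives $u\ge-C$.

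Suppose that $\min u\to+\infty$ along a sequence. Fix a $C^2$-small function $\underline u$ with $\pa\underline u/\pa\vec n>0$. Eventually $u-\underline u$ attains its minimum in the interior, and there $A_u\ge A_{\underline u}$. This is impossible, since the right side of \eqref{path} tends to zero. So $|u|\le C$. Theorem \ref{Tloc} now bounds all derivatives and keeps $\lambda(A_u)$ in a compact subset of $\Gamma_2^+$. At $s=1$ this proves the compactness assertions.

\emph{Step 2: the degree.} Let $s=0$. Evaluating the equation at the maximum and the minimum of $u$ gives $\bar u=0$. The strong maximum principle and the Hopf lemma then give $u=0$. The same argument shows that the linearization at $0$ is injective.

Problem \eqref{path} defines a smooth family of Fredholm maps of index zero, from the open set of admissible functions in $C^{4,\alpha}(M)$ to $C^{2,\alpha}(M)\times C^{3,\alpha}(\pa M)$. Its zero set is compact. At $s=0$ there is exactly one zero, and it is nondegenerate. By homotopy invariance of the mod $2$ degree \cite{Sm}, there is a zero at $s=1$. It is smooth by elliptic regularity.\qed

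\appendix
\section{Appendix: Proof of Proposition \ref{Pint}}\label{App}

Here all integrals, and the operators $\Delta$ and $\nabla$, refer to $\Sp^n$. We write $z=-\cos\theta$, so that $w=(1-z)^{-1}$, $\sin\theta=r/w$ and $X=\nabla z$. Let $Y_j$ be a normalized harmonic on $\Sp^m$, and let $p_j=r^jY_j$. A direct computation gives
\begin{equation}\label{lap}
\Delta(w^ip_j)=(i+j)(2i+2-n)w^{i+1}p_j+i(n-1-i)w^ip_j .
\end{equation}
For $F=\varphi(z)Y_j\sin^j\theta$ put $F^+=\varphi'(z)Y_{j+1}\sin^{j+1}\theta$. Integration by parts gives
\begin{equation}\label{ladder}
\int z|\nabla F|^2=\int z(F^+)^2+j(j+n)\int zF^2 .
\end{equation}

\begin{lemma}\label{Lone}
Let $F=w^ip_jP(r^2)\ne0$, with $P$ a polynomial and $i,j\ge0$. Suppose that $n\le26$ and $i+j\ge3$, or that $P$ is constant and $i+j\ge1$. Then $\int zF^2>0$ if $F\in L^2$, and $\int z|\nabla F|^2>0$ if $F\in H^1$.
\end{lemma}

\begin{proof}
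The function $F^+$ has the same form, with $j+1$ in place of $j$. So by \eqref{ladder} it suffices to prove the first claim. Up to a positive factor, $\int zF^2$ equals
\[
\int_0^\infty P(t)^2(t-1)\,t^{\alpha-1}(1+t)^{-\alpha-\beta}dt,\qquad\alpha=\tfrac n2+j,\quad\beta=\tfrac n2+1-2i-j,
\]
where $2\deg P+1<\beta$. The orthogonal polynomials for the weight $t^{\alpha-1}(1+t)^{-\alpha-\beta}$ are
\[
Q_l(t)=\sum_s\binom{\alpha+l-1}{l-s}\binom{\beta-l}s(-t)^s .
\]
By Heine's formula, the leading minor of size $l$ of our form is a positive multiple of $Q_l(1)$. This is the coefficient of $x^l$ in $(1-x^2)^{B}(1+x)^D$, where $B=\beta-l$ and $D=2(i+j+l-1)$. For $l=1$ it is $D>0$, which settles constant $P$.

In the other case $\beta\le11$. So $l\le5$, $l-1<B\le11-l$ and $D\ge2l+4$. For $l=2,3,4,5$ the coefficients are
\[
\tbinom D2-B,\qquad\tbinom D3-BD,\qquad\tbinom D4-B\tbinom D2+\tbinom B2,\qquad\tbinom D5-B\tbinom D3+\tbinom B2D .
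\]
In each one the first term exceeds the second, except possibly when $l=5$ and $D=14$. There the value is $2002-364B+7B(B-1)\ge28$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pint}]
\emph{Step 1: reduction.} The tensor $E=E(k)$ is trace free and divergence free. It is determined by $H$, since $\phi$ is unique up to first eigenfunctions. Adding $\Lie_Yg_0$ to $k$, with $Y$ polynomial of degree at most $d+1$, changes neither $E$ nor $\mathcal Y:=\int\langle E,XH\rangle$. Recall that $\PP=\int z|E|^2+\frac12\mathcal Y$.

Let $\mathcal R$ be the linearization of the curvature tensor minus the tensor of constant curvature one. It satisfies the second Bianchi identity. Its Lanczos--Lovelock tensor is therefore divergence free. The trace of this tensor is a nonzero multiple of $|W|^2-4(n-2)(n-3)|E|^2$, where $W=W(k)$. Contracting with $X$ and integrating gives
\begin{equation}\label{lanc}
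4(n-2)(n-3)\int z|E|^2=\int z|W|^2 .
\end{equation}
There is no contribution from infinity, because $2d<n-4$.

We decompose $H$ into tensor harmonics, as in \cite{KMS}. Let $V_j$ and $T_j$ denote vectors and symmetric matrices whose entries are harmonic homogeneous polynomials of degree $j$, with $y\cdot V_j=0$ and $T_jy=0$. Write $y\odot V=y\otimes V+V\otimes y$. Over $\R[r^2]$, the symmetric matrix polynomials are spanned by
\[
T_j;\qquad y\odot V_j,\ \ \Lie_{V_j}g_{\rm E};\qquad p_j\,y\otimes y,\ \ y\odot\pa p_j,\ \ \pa^2p_j,\ \ p_jI .
\]
Using the vector fields $r^{2i}V_j$, $r^{2i}\pa p_j$ and $r^{2i}p_jy$, we reduce $H$ modulo $\bigoplus\mathcal N_j$ to a sum of terms
\[
P(r^2)T_j,\qquad P(r^2)\,y\odot V_j,\qquad P(r^2)p_j\,y\otimes y,\qquad j\ge2 .
\]
Different types and different $j$ give inequivalent representations of $O(n)$, so they are orthogonal for $\PP$. We treat each separately.

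In the frame $w\pa_{y_i}$, the entries of $W$ are $w^2$ times polynomials. These polynomials have a radial part only for the type $T_2$, which is the representation of algebraic Weyl tensors. For every other type with $W\ne0$, Lemma \ref{Lone} and \eqref{lanc} give $\int z|E|^2>0$. If $d\le3$, only $T_2$, $T_3$ and $V_2$ occur, and all radial polynomials are constant, so this holds for $T_2$ as well.

\emph{Step 2: the sign of $\mathcal Y$.} For $H=P\,T_j$ we may take $\phi=0$. Then $E=-\frac1{4a}\Delta H$ entrywise, so
\begin{equation}\label{TT}
\mathcal Y=\frac14\int z|\nabla H|^2,\qquad16a^2\PP=\int z\big(|\Delta H|^2+2a^2|\nabla H|^2\big),
\end{equation}
with derivatives taken entrywise. By Lemma \ref{Lone}, $\mathcal Y\ge0$ if $j\ge3$ or $P$ is constant.

For $H=y\odot V$ with $V=PV_j$, again $\phi=0$. The Codazzi equation of the spheres $\theta=\text{const}$, with $N=\pa_\theta$, gives $E(N,\cdot)=\frac{\lambda_j-m}{4a\sin^2\theta}\,rV$. Hence
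\[
\mathcal Y=\frac{\lambda_j-m}2\int z|wV|^2\ge0 .
\]

For $H=Pp_j\,y\otimes y$, the deformation is that of $e^{-2v}\big((1+\ell)^2d\theta^2+\sin^2\theta\,g_{\Sp^m}\big)$, with $\ell=\frac12r^2Pp_j$. Put $U=E_{NN}\sin^2\theta$ and $q=v'+(\ell-v)\cot\theta$. The Codazzi equation gives $E(N,\cdot)=dq$ in tangential directions. The Gauss equation and $\dv E=0$ give
\[
U=(\lambda_j-m)v-mq\sin\theta\cos\theta,\qquad U'+2aU\cot\theta=\lambda_jq .
\]
Eliminating $v$ and $q$, we obtain
\[
(2a-\Delta)U=\frac{\lambda_j(\lambda_j-m)}mF,\qquad F=\frac\ell{\sin^2\theta}=\frac12w^2Pp_j .
\]
The operator $2a-\Delta$ is injective on $H^1$. By \eqref{lap} it maps $\{wp_jQ(r^2):\deg Q\le\deg P\}$ into, and hence onto, $\{w^2p_jQ(r^2):\deg Q\le\deg P\}$. So $U=wp_jQ(r^2)$. Integration by parts and Lemma \ref{Lone} now give
\[
\mathcal Y=2\int U(XF-2zF)=\frac{2am}{\lambda_j(\lambda_j-m)}\int z\big(|\nabla U|^2+4aU^2\big)\ge0 .
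\]

\emph{Step 3: the type $T_2$ for $n\le26$.} By \eqref{lap} and Lemma \ref{Lone}, $\int z|\Delta H|^2>0$ for $H\ne0$. For $n\le24$, the Pohozaev form of the Yamabe equation is positive by \cite[Proposition A.4]{KMS}. On trace-free, divergence-free polynomials with $Hy=0$, that form is a positive multiple of $\int z|\nabla H|^2$. So $\PP>0$ by \eqref{TT}.

Let $n=25$ or $26$, so that $d\le10$. The entries of $H$ are sums of orthogonal terms $F=\varphi\,Y_2\sin^2\theta$, with $\varphi$ in the span of $w^2,\dots,w^6$. The form $\int zF^2$ couples only harmonics on $\Sp^n$ of consecutive degrees $l$ and $l+1$. In $\int z|\nabla F|^2$ and $\int z(\Delta F)^2$ this coupling is multiplied by $x$ and $x(x+n-1)$ respectively, where $x=l(l+n)$. The map $F\mapsto F^+$ preserves $l$. Applying \eqref{ladder} twice therefore gives
\[
\int z\big((\Delta F)^2+2a^2|\nabla F|^2\big)=\int_{-1}^1z(1-z^2)^{\mu-1}\big[b_0\varphi^2+b_1(1-z^2)\varphi'^2+(1-z^2)^2\varphi''^2\big]dz,
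\]
where $\mu=\frac n2+2$, $b_0=(n+2)(n^2+2n+10)$ and $b_1=\frac12(n^2+8n+28)$. We use
\[
\int_{-1}^1z(1-z^2)^{\mu-1}w^\sigma dz=\frac{\sigma\,2^{2\mu-\sigma-1}\Gamma(\mu)\Gamma(\mu-\sigma)}{\Gamma(2\mu-\sigma+1)} .
\]
In the basis $(2w)^\alpha$, $2\le\alpha\le6$, the matrix of the form is a positive multiple of
\[
\frac{\Gamma(\varrho)}{\Gamma(n+5-\sigma)}\Big[b_0\sigma\varrho(\varrho+1)+b_1\mu\alpha\beta(\sigma+2)\varrho+\mu(\mu+1)\alpha(\alpha+1)\beta(\beta+1)(\sigma+4)\Big],
\]
where $\sigma=\alpha+\beta$ and $\varrho=\frac n2-\sigma$. After division by its first entry this $5\times5$ matrix is rational. Gaussian elimination gives the following pivots, rounded to four digits:
\[
\begin{array}{c|ccccc}
n=25&1&1.239&7.826&394.0&1.773\cdot10^6\\
n=26&1&1.065&4.950&102.7&1887
\end{array}
\]
Both matrices are positive definite.

Thus $\PP\ge0$ on every component, with strict inequality whenever $W\ne0$. Since $H\notin\bigoplus\mathcal N_j$, some component has $W\ne0$.
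\end{proof}

\end{document}
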